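\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theoremI}{Theorem}
\renewcommand{\thetheoremI}{\Alph{theoremI}}
\newtheorem{corollaryI}[theoremI]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definitionI}[theoremI]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\newcommand{\dKK}{d_{\mathrm{KK}}}
\newcommand{\bA}{\mathbf{A}}
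\newcommand{\bB}{\mathbf{B}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Approximate isometries and nuclear $\Cs$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Amir--Cambern theorem for separable nuclear $\Cs$-algebras: any $\Cs$-algebra whose Banach--Mazur distance to such an algebra is less than a universal constant greater than one is Jordan $^*$-isomorphic to it. This removes complete boundedness from the theorem of Ricard and Roydor. Linearity can be removed as well. It suffices that the unit balls be close in the Gromov--Hausdorff distance, and for unital algebras one may use the unit spheres or the unitary groups instead. We deduce these results from a theorem about arbitrary $\Cs$-algebras: their unit balls are close as abstract metric spaces if and only if, after the product of one algebra is reversed on an ideal, they admit faithful representations that are close in the sense of Kadison and Kastler.
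\end{abstract}

\maketitle

\section*{Introduction}

The norm of an operator algebra carries a great deal of algebraic information. In the commutative case, the Banach--Stone theorem recovers a compact space $K$ from the Banach space $C(K)$, and it does so in a stable way. Amir \cite{Am} and Cambern \cite{Ca} showed that $K$ and $L$ are homeomorphic as soon as there is a linear isomorphism $T\colon C(K)\to C(L)$ with $\|T\|\|T^{-1}\|<2$. Nonlinear versions were found by Jarosz \cite{Ja}, Dutrieux and Kalton \cite{DK}, and G\'orak \cite{Go}.

The noncommutative Banach--Stone theorem is due to Kadison \cite{Ka} (see \cite{PS} for the non-unital case): two $\Cs$-algebras are linearly isometric exactly when they are Jordan $^*$-isomorphic. Linear isomorphisms of unrestricted distortion remember far less. By a theorem of Kirchberg \cite{Ki}, all separable nuclear $\Cs$-algebras that are not of type I are isomorphic as Banach spaces. Between these extremes lies the Amir--Cambern problem for nuclear $\Cs$-algebras: does an isomorphism of small distortion force a Jordan $^*$-isomorphism?

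Ricard and Roydor \cite{RR} gave a positive answer for separable nuclear $\Cs$-algebras, and for von Neumann algebras, under the stronger hypothesis that $\|T\|_{\mathrm{cb}}\|T^{-1}\|_{\mathrm{cb}}$ is close to $1$. They then obtain a $^*$-isomorphism. Roydor \cite{Ro} later treated the ordinary Banach--Mazur distance between von Neumann algebras, assuming that certain Hochschild cohomology groups vanish. To our knowledge, the problem for nuclear $\Cs$-algebras and the ordinary Banach--Mazur distance has remained open. We solve it here for separable algebras, in a form that uses neither the matrix norms nor the linear structure. Write $A^1$ for the closed unit ball of $A$ with its norm metric, and $\dGH$ for the Gromov--Hausdorff distance.

\begin{theoremI}\label{A}
There is a constant $\delta_0>0$ with the following property. If $A$ is a separable nuclear $\Cs$-algebra and $B$ is any $\Cs$-algebra with
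\[\dGH(A^1,B^1)<\delta_0,\]
then $A$ and $B$ are Jordan $^*$-isomorphic. If $A$ is also prime, then $B$ is $^*$-isomorphic to $A$ or to $A^{\op}$. For unital $A$ and $B$, the same holds with the unit spheres or the unitary groups in place of the unit balls.
\end{theoremI}

\begin{corollaryI}\label{B}
Let $A$ be a separable nuclear $\Cs$-algebra and $B$ a $\Cs$-algebra. The following are equivalent.
\begin{enumerate}
\item $A$ and $B$ are Jordan $^*$-isomorphic.
\item There is a linear isomorphism $T\colon A\to B$ with $\|T\|\|T^{-1}\|<1+\delta_0$.
\item There are $1\le M<\sqrt{1+\delta_0}$, $L\ge0$, and a map $T\colon A\to B$ with $L$-dense range such that for all $x,y\in A$,
\[M^{-1}\|x-y\|-L\le\|T(x)-T(y)\|\le M\|x-y\|+L.\]
\end{enumerate}
\end{corollaryI}

Nuclearity and separability enter only in the last step of the proof, where we apply the perturbation theorem of Christensen, Sinclair, Smith, White, and Winter \cite{CSSWW}. That theorem concerns algebras which already act on one Hilbert space and have close unit balls there, as in the work of Kadison and Kastler \cite{KK}. Our task is to produce such representations from metric data. The norm cannot detect the order of multiplication, so we must allow the following operation, which is modeled on the orientations of state spaces in \cite{AHS}.

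\begin{definitionI}\label{C}
Let $I_+$ and $I_-$ be closed ideals in a $\Cs$-algebra $B$ such that $I_+\cap I_-=0$ and $B/(I_++I_-)$ is commutative. Let $e\in B^{**}$ be the central projection supporting $I_-$. We write $B^\bullet$ for the involutive Banach space $B$ with the product
\[x\bullet y\coloneqq(1-e)xy+eyx,\]
and we call $B^\bullet$ a \emph{reorientation} of $B$.
\end{definitionI}

\noindent A reorientation is a $\Cs$-algebra, and the identity map $B\to B^\bullet$ is a Jordan $^*$-isomorphism (Remark~\ref{reorient}). For $\Cs$-algebras $A$ and $B$, let $\dKK(A,B)$ be the infimum of the Hausdorff distances between $\pi(A^1)$ and $\sigma(B^1)$, taken over all faithful representations $\pi$ and $\sigma$ on a common Hilbert space. Clearly $\dGH(A^1,B^1)\le\dKK(A,B^\bullet)$ for every reorientation. Our main technical result is a converse which holds for all $\Cs$-algebras.

\begin{theoremI}\label{D}
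For every $\eps>0$ there is $\delta>0$ such that whenever $A$ and $B$ are $\Cs$-algebras with $\dGH(A^1,B^1)<\delta$, some reorientation of $B$ satisfies $\dKK(A,B^\bullet)<\eps$. For unital $A$ and $B$, the same holds with the unit spheres or the unitary groups in place of the unit balls.
\end{theoremI}

The route from one distance to the other passes through maps that satisfy all the algebraic identities only approximately, as in \cite{Fa,MV}. They need not be linear or continuous.

\begin{definitionI}\label{E}
A map $f\colon A^1\to B$ is an \emph{$\eps$-isomorphism} if the following hold for all $x,y\in A^1$ and all $\alpha,\beta\in\C$ with $|\alpha|+|\beta|\le1$:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\|f(\alpha x+\beta y)-\alpha f(x)-\beta f(y)\|\le\eps$;
\item $\|f(x^*)-f(x)^*\|\le\eps$;
\item $\big|\|f(x)\|-\|x\|\big|\le\eps$;
\item each element of $B^1$ is within $\eps$ of an element of $f(A^1)$;
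\item $\|f(xy)-f(x)f(y)\|\le\eps$.
\end{enumerate}
It is a \emph{Jordan $\eps$-isomorphism} if it satisfies (a)--(d), and (e) holds with both products replaced by the Jordan product $x\circ y=\frac12(xy+yx)$.
\end{definitionI}

\begin{theoremI}\label{F}
There are constants $C_0,\eps_0>0$ such that for every $\eps$-isomorphism $f\colon A^1\to B$ with $0<\eps\le\eps_0$, there are faithful representations $\pi$ of $A$ and $\sigma$ of $B$ on one Hilbert space with
\[\|\sigma(f(a))-\pi(a)\|\le C_0\eps\quad\text{for all }a\in A^1.\]
In particular, $\dKK(A,B)\le(C_0+1)\eps$.
\end{theoremI}

Let us compare this approach with the earlier ones. The arguments of \cite{RR,Ro} use a linear map to transport one product to the other algebra, and then correct it by cohomological methods. In our setting there is no linear map to start from. The nonlinear stability theorems of Farah \cite{Fa} and of McKenney and Vignati \cite{MV} deal with finite-dimensional algebras and their inductive limits, whereas our algebras may contain no nontrivial projections. We find the required matrix algebras in the biduals. An iterated limit lets $f$ act on the finite-dimensional corners of each irreducible representation. We correct it on those corners, with an error independent of the dimension, and assemble the corrections into a unitary.

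We prove Theorem~\ref{F} in Section~\ref{s:implement}. Section~\ref{s:orient} turns approximate Jordan isomorphisms into approximate isomorphisms, and Section~\ref{s:metric} obtains the former from metric data. These two sections use ultraproducts, so we get no numerical value for $\delta_0$. The remaining statements above are proved in Section~\ref{s:final}.

\section{Preliminaries}

The $\Cs$-algebras $A$ and $B$ are always nonzero, but need not be unital or separable. We write $A^1_+$ for the positive contractions in $A$ and $\tilde A=A+\C1\subset A^{**}$. A representation and its normal extension to the bidual are denoted by the same symbol. Taking $\alpha=-\beta=\frac12$ in Definition~\ref{E}(a) and using (c) gives
\begin{equation}\label{lip}
\|f(x)-f(y)\|\le\|x-y\|+4\eps\qquad(x,y\in A^1).
\end{equation}

A \emph{correspondence} between metric spaces $X$ and $Y$ is a set $R\subset X\times Y$ that projects onto both factors. Its \emph{distortion} is the supremum of $|d(x,x')-d(y,y')|$ over $(x,y),(x',y')\in R$, and $\dGH(X,Y)$ is half the infimum of these distortions. If $\dGH(X,Y)<\delta$, then there is a map $X\to Y$ that changes distances by at most $2\delta$ and has $2\delta$-dense range.

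We fix a free ultrafilter $\omega$ on $\mathbb N$. The norm ultraproduct of a sequence of $\Cs$-algebras is denoted by $\prod_\omega A_n$, and the class of a bounded sequence by $[x_n]$. Contractions, norm-one elements, and unitaries in an ultraproduct are represented by sequences of elements of the same kind.

The perturbation theorem mentioned in the introduction reads as follows.

\begin{theorem}[{\cite{CSSWW}}]\label{cssww}
There is a constant $\gamma_0>0$ such that if $A$ is a separable nuclear $\Cs$-algebra and $B$ is a $\Cs$-algebra with $\dKK(A,B)<\gamma_0$, then $A$ and $B$ are $^*$-isomorphic.
\end{theorem}

We also need the following descriptions of exact isometries.

\begin{theorem}\label{isom}
Let $A$ and $B$ be $\Cs$-algebras.
\begin{enumerate}
\item \textnormal{(Mankiewicz \cite{Ma})} A surjective isometry $A^1\to B^1$ extends to a surjective real-linear isometry $A\to B$.
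\item \textnormal{(Mori--Ozawa \cite{MO})} If $A$ is unital, the same is true for a surjective isometry between the unit spheres.
\item \textnormal{(Chu--Dang--Russo--Ventura \cite{CDRV})} A surjective real-linear isometry $A\to B$ preserves the triple product $\{x,y,z\}=\frac12(xy^*z+zy^*x)$.
\item \textnormal{(Hatori--Moln\'ar \cite{HM})} If $A$ and $B$ are unital and $g$ is a surjective isometry between their unitary groups, then there are a Jordan $^*$-isomorphism $J\colon A\to B$ and a central projection $q\in B$ such that for all self-adjoint $a\in A$,
\[g(e^{ia})=g(1)\big(qe^{iJ(a)}+(1-q)e^{-iJ(a)}\big).\]
\end{enumerate}
\end{theorem}

Lastly, we record the forms of Kadison's transitivity theorem and of excision \cite{AAP} that we will use.

\begin{lemma}\label{trans}
Let $\pi\colon A\to\BB(H)$ be an irreducible representation, and let $P$ be the projection onto a nonzero finite-dimensional subspace $E\subset H$.
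\begin{enumerate}
\item For each contraction $k\in\BB(E)$ there is $a\in A^1$ such that $\pi(a)$ commutes with $P$ and $\pi(a)|_E=k$. We can take $a$ self-adjoint or positive if $k$ is. In particular, $\pi(A^1)\xi$ is the closed unit ball of $H$ for each unit vector $\xi$.
\item There is a net $(h_\lambda)$ in $A^1_+$ with $\pi(h_\lambda)P=P$ such that $\|xh_\lambda\|\to0$ for every $x\in\tilde A$ with $\pi(x)P=0$.
\item If $E$ is spanned by a unit vector $\xi$ and $\varphi=\langle\pi(\cdot)\xi,\xi\rangle$, then $\|h_\lambda ah_\lambda-\varphi(a)h_\lambda^2\|\to0$ for all $a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For self-adjoint $k$, Kadison's transitivity theorem \cite[Section 2.7]{Pe} gives a self-adjoint $a\in A$ with $\pi(a)|_E=k$, and then $\pi(a)$ commutes with $P$. So restriction to $E$ is a surjective $^*$-homomorphism from $\{a\in A:[\pi(a),P]=0\}$ onto $\BB(E)$. Contractions lift along it as claimed.

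(ii) Choose $c\in A^1_+$ with $\pi(c)P=P$. Let $(e_\lambda)$ be a right approximate unit of positive contractions in the closed left ideal $N=\{x\in A:\pi(x)P=0\}$, and set $h_\lambda=c(1-e_\lambda)c$. If $x\in\tilde A$ and $\pi(x)P=0$, then $xc\in N$, and so $xh_\lambda\to0$.

(iii) Put $x=a-\varphi(a)1$. Since $\pi(x)\xi\perp\xi$, part (i) gives $d\in A^1_+$ with $\pi(d)\xi=\xi$ and $\pi(dx)\xi=0$. By (ii),
\[h_\lambda xh_\lambda=h_\lambda(dxh_\lambda)+\big((1-d)h_\lambda\big)^*xh_\lambda\longrightarrow0.\qedhere\]
\end{proof}

\section{Implementing an approximate isomorphism on a Hilbert space}\label{s:implement}

This section is devoted to Theorem~\ref{F}. Throughout, $s\approx t$ means $\|s-t\|\le C\eps$ for a numerical constant $C$, and $\eps$ is assumed smaller than a suitable numerical constant. The constant $C$ may change from one occurrence to the next, but it never depends on the algebras, the elements, or any dimension. Since closed balls are weak$^*$-closed, such estimates pass to weak$^*$-limits.

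We begin with matrix algebras. Stability of this kind is due to Farah \cite{Fa} and to McKenney and Vignati \cite{MV}, and the averaging argument is the standard one for $\eps$-representations \cite{Kaz,BOT}. We include a proof in order to have the linear estimate in the form we need.

\begin{lemma}\label{matrix}
Let $D$ be a unital $\Cs$-algebra and $F\colon\M_n^1\to D$ a map bounded by $2$. Suppose that $F(1)\approx1$ and that
\begin{gather*}
F(k^*)\approx F(k)^*,\qquad F(kl)\approx F(k)F(l),\\
F(\alpha k+\beta l)\approx\alpha F(k)+\beta F(l)
\end{gather*}
for all $k,l\in\M_n^1$ and $|\alpha|+|\beta|\le1$. Then there is a unital $^*$-homomorphism $\theta\colon\M_n\to D$ with $\theta(k)\approx F(k)$ for all $k\in\M_n^1$.
\end{lemma}

\begin{proof}
For $k\ne l$ we have
\[F(k)-F(l)\approx2F\big(\tfrac12(k-l)\big)\approx\|k-l\|\,F\big((k-l)/\|k-l\|\big),\]
so $\|k-l\|\le\eps$ implies $F(k)\approx F(l)$. For $u\in U(n)$ we have $F(u)^*F(u)\approx1\approx F(u)F(u)^*$. Using a partition of unity subordinate to a finite cover of $U(n)$ by $\eps$-balls, and then taking polar parts, we obtain a norm-continuous map $w\colon U(n)\to U(D)$ with $w(u)\approx F(u)$. Its defect
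\[\eta\coloneqq\sup_{u,u'}\|w(uu')-w(u)w(u')\|\]
satisfies $\eta\approx0$, and we may assume $\eta\le1/32$.

Integrating against Haar measure, set
\[\bar w(u)=\int w(v)^*w(vu)\,dv,\qquad\Delta(v,u)=w(v)^*w(vu)-\bar w(u).\]
Then $\|\bar w(u)-w(u)\|\le\eta$ and $\|\Delta(v,u)\|\le2\eta$. Moreover $\bar w(1)=1$, $\bar w(u)^*=\bar w(u^{-1})$, and
\[\bar w(u^{-1}u')-\bar w(u)^*\bar w(u')=\int\Delta(v,u)^*\Delta(v,u')\,dv.\]
The right side has norm at most $4\eta^2$. Hence the polar part $w'(u)$ of the invertible contraction $\bar w(u)$ lies within $4\eta^2$ of $\bar w(u)$. The continuous map $w'$ is within $2\eta$ of $w$ and has defect at most $16\eta^2\le\eta/2$. Iterating, we obtain in the limit a norm-continuous homomorphism $\rho\colon U(n)\to U(D)$ within $4\eta$ of $w$. Thus $\rho(u)\approx F(u)$.

Let $\theta\colon\M_n\to D$ be the complexified differential of $\rho$. It is $^*$-linear, it preserves commutators, and $\rho(e^{itk})=e^{it\theta(k)}$ for self-adjoint $k$. If $r\in\M_n$ is a projection, then $\theta(r)$ has spectrum in $\mathbb Z$, and
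\[e^{it\theta(r)}\approx F(e^{itr})\approx2F\big(\tfrac12(1-r)+\tfrac12e^{it}r\big)\approx F(1-r)+e^{it}F(r).\]
The spectral projections of $\theta(r)$ are the Fourier coefficients of the left side. Those at integers other than $0$ and $1$ have norm less than $1$, so they vanish. Therefore $\theta(r)$ is a projection and $\theta(r)\approx F(r)$. In particular $\theta(1)=1$.

A linear map that takes projections to projections preserves their orthogonality. By the spectral theorem, $\theta$ preserves squares of self-adjoint elements, and hence Jordan products. As it also preserves commutators, it is multiplicative. It follows that $\theta(u)=\rho(u)\approx F(u)$ for unitary $u$. Every contraction in $\M_n$ is the average of two unitaries, which gives the estimate on all of $\M_n^1$.
\end{proof}

For the rest of the section, fix an $\eps$-isomorphism $f\colon A^1\to B$. Given an irreducible representation $\pi\colon A\to\BB(H)$ and a nonzero finite-dimensional subspace $E\subset H$ with projection $P_E$, put
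\[D_E=\{h\in A^1_+:\pi(h)P_E=P_E\}.\]
The next lemma constructs a projection in $B^{**}$ that serves as the image of $P_E$ under $f$.

\begin{lemma}\label{proj}
There is a nonzero projection $p=p_E\in B^{**}$ such that
\begin{enumerate}
\item $f(x)p\approx f(y)p$ whenever $x,y\in A^1$ and $\pi(x)P_E=\pi(y)P_E$;
\item $f(h)p\approx p$ for all $h\in D_E$;
\item $\|pb-b\|\le\sup_{h\in D_E}\|f(h)b-b\|+C\eps\|b\|$ for all $b\in B^{**}$;
\item $pB^{**}p=\C p$ if $\dim E=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $(h_\lambda)$ from Lemma~\ref{trans}(ii) and put $b_\lambda=f(h_\lambda)$. After passing to a subnet, $(b_\lambda)$ converges weak$^*$ to some $s\in B^{**}$. For $x,y$ as in (i), we have $\|xh_\lambda-yh_\lambda\|\to0$. So for large $\lambda$, \eqref{lip} gives
\[f(x)b_\lambda\approx f(xh_\lambda)\approx f(yh_\lambda)\approx f(y)b_\lambda.\]
Likewise, for $h\in D_E$ we have $\|hh_\lambda-h_\lambda\|\to0$, and hence
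\begin{equation}\label{absorb}
f(h)b_\lambda\approx b_\lambda\quad\text{for large }\lambda.
\end{equation}
In the limit, (i) and (ii) hold with $s$ in place of $p$. Also
\[\|sb-b\|\le\sup_{h\in D_E}\|f(h)b-b\|\qquad(b\in B^{**}),\]
because $sb$ is the weak$^*$-limit of $f(h_\lambda)b$. Taking $b=s$ yields $s^2\approx s$, and $s^*\approx s$ because $b_\lambda^*\approx b_\lambda$. So the spectral projection $p$ of $\re s$ for $(\frac12,\infty)$ satisfies $p\approx s$, and (i)--(iii) follow.

To see that $p\neq0$, choose states $\chi_\lambda$ on $B$ with $\chi_\lambda(b_\lambda^*b_\lambda)=\|b_\lambda\|^2\approx1$. Let $\psi\in B^*$ be a weak$^*$-cluster point of the functionals $\chi_\lambda(b_\lambda^*\,\cdot\,b_\lambda)$. Then $\|\psi\|\le(1+\eps)^2$, and \eqref{absorb} shows that $\psi(f(h))\approx1$ for every $h\in D_E$. Thus $\psi(p)\approx\psi(s)\approx1$.

Now suppose $\dim E=1$, and let $a\in A^1$. By Lemma~\ref{trans}(iii) there is $h\in D_E$ with $\|hah-\varphi(a)h^2\|\le\eps$. Using (ii) and its adjoint, we get
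\[pf(a)p\approx pf(h)f(a)f(h)p\approx pf(hah)p\approx\varphi(a)pf(h^2)p\approx\varphi(a)p.\]
By Definition~\ref{E}(d), every element of $pB^1p$ is within $C\eps$ of the compact set $\{\alpha p:|\alpha|\le1\}$. By weak$^*$-density, the same is true of every contraction in $pB^{**}p$. Since $C\eps<1$, Riesz's lemma gives (iv).
\end{proof}

\begin{proposition}\label{irrep}
For each irreducible representation $\pi\colon A\to\BB(H)$, there is an irreducible representation $\sigma\colon B\to\BB(H)$ with $\sigma(f(a))\approx\pi(a)$ for all $a\in A^1$.
\end{proposition}

\begin{proof}
Fix a unit vector $\xi_0\in H$ and set $p_0=p_{\C\xi_0}$. This is a minimal projection of $B^{**}$, so there are an irreducible representation $\tau\colon B\to\BB(K)$ and a unit vector $\eta_0\in K$ with $\tau(p_0)\eta_0=\eta_0$. We first construct a linear contraction $V\colon H\to K$ such that
\begin{equation}\label{vector}
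V\pi(a)\xi_0\approx\tau(f(a))\eta_0\qquad(a\in A^1).
\end{equation}

Let $E\subset H$ be a finite-dimensional subspace containing $\xi_0$, and write $p=p_E$. Since $D_E\subset D_{\C\xi_0}$, Lemma~\ref{proj}(ii) for $p_0$ and Lemma~\ref{proj}(iii) for $p$ give
\begin{equation}\label{nested}
pp_0\approx p_0.
\end{equation}
Suppose that $a\in A^1$ and that $\pi(a)$ commutes with $P_E$. For $h\in D_E$ we have $\pi(ha)P_E=\pi(a)P_E$, so $f(h)f(a)p\approx f(ha)p\approx f(a)p$ by Lemma~\ref{proj}(i). Lemma~\ref{proj}(iii) then gives
\begin{equation}\label{invariant}
pf(a)p\approx f(a)p.
\end{equation}

For each contraction $k\in\BB(E)$, choose a lift $a_k$ as in Lemma~\ref{trans}(i), and define $F(k)=pf(a_k)p$. By Lemma~\ref{proj}(i), a different lift changes $F(k)$ by at most $C\eps$. The elements $a_k^*$, $\alpha a_k+\beta a_l$, and $a_ka_l$ are lifts of $k^*$, $\alpha k+\beta l$, and $kl$, and the elements of $D_E$ are lifts of $1$. Moreover, by \eqref{invariant},
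\[F(k)F(l)\approx pf(a_k)f(a_l)p\approx pf(a_ka_l)p\approx F(kl).\]
So Lemma~\ref{matrix} applies to $F$ with $D=pB^{**}p$. Together with \eqref{invariant}, it provides a $^*$-homomorphism $\theta_E\colon\BB(E)\to pB^{**}p$ with
\[\theta_E(k)\approx f(a_k)p\qquad(\|k\|\le1).\]

For $\xi\in E$, let $k_\xi\in\BB(E)$ be the operator $\langle\,\cdot\,,\xi_0\rangle\xi$. The formula $V_E\xi=\tau(\theta_E(k_\xi))\eta_0$ defines a linear contraction $E\to K$. If $a\in A^1$ and $\xi=\pi(a)\xi_0$ lies in $E$, then \eqref{nested} and Lemma~\ref{proj}(i) for $p_0$ give
\[\theta_E(k_\xi)p_0\approx f(a_{k_\xi})pp_0\approx f(a_{k_\xi})p_0\approx f(a)p_0.\]
Hence $V_E\pi(a)\xi_0\approx\tau(f(a))\eta_0$, with a constant independent of $E$. As $E$ increases, any weak operator cluster point $V$ of the net $(V_EP_E)_E$ satisfies \eqref{vector}.

Next we show that $V$ is close to an intertwining unitary. Every vector $\xi$ in the unit ball of $H$ has the form $\pi(a')\xi_0$ with $a'\in A^1$. For $a\in A^1$, two applications of \eqref{vector} give
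\[\tau(f(a))V\xi\approx\tau(f(a)f(a'))\eta_0\approx\tau(f(aa'))\eta_0\approx V\pi(a)\xi.\]
Applying this to $a^*$ as well and taking adjoints, we obtain the operator norm estimates
\begin{equation}\label{inter}
\tau(f(a))V\approx V\pi(a),\qquad V^*\tau(f(a))\approx\pi(a)V^*.
\end{equation}
Taking $a\in D_{\C\xi_0}$ in \eqref{vector} also shows that $V\xi_0\approx\eta_0$.

By \eqref{inter}, $V^*V\pi(a)\approx\pi(a)V^*V$ for all $a\in A^1$. Given a unit vector $\xi\in H$, choose $a\in A^1$ with $\pi(a)\xi_0=\xi$. Then $\pi(a)^*\xi=\xi_0$, and so
\[\langle V^*V\xi,\xi\rangle\approx\langle\pi(a)V^*V\xi_0,\xi\rangle=\|V\xi_0\|^2\approx1.\]
Thus $V^*V\approx1$. Similarly, \eqref{inter} and Definition~\ref{E}(d) give $VV^*\tau(b)\approx\tau(b)VV^*$ for all $b\in B^1$. Since $\tau$ is irreducible and $1\ge\|V^*\eta_0\|\ge|\langle\eta_0,V\xi_0\rangle|\approx1$, the same argument gives $VV^*\approx1$. So $V$ is invertible, and its polar part is a unitary $U\approx V$. We take $\sigma=U^*\tau(\cdot)U$.
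\end{proof}

\begin{proof}[Proof of Theorem~\ref{F}]
Choose irreducible representations $\pi_i$ of $A$ whose direct sum $\pi$ is faithful. Let $\sigma$ be the direct sum of the corresponding representations from Proposition~\ref{irrep}. Then $\sigma(f(a))\approx\pi(a)$ for all $a\in A^1$. If $b\in B$ has norm one and $f(a)\approx b$, then $\|\sigma(b)\|\approx\|a\|\approx\|f(a)\|\approx1$. Hence $\sigma$ is faithful. The bound on $\dKK(A,B)$ follows from Definition~\ref{E}(c) and (d).
\end{proof}

\section{Approximate Jordan isomorphisms and orientation}\label{s:orient}

We now show that an approximate Jordan isomorphism becomes an approximate isomorphism once its target is suitably reoriented.

\begin{remark}\label{reorient}
In Definition~\ref{C}, every commutator $[x,y]$ in $B$ lies in $I_+\oplus I_-$. Hence $e[x,y]\in I_-$, and $x\bullet y=xy-e[x,y]$ belongs to $B$. So $B^\bullet$ is a $\Cs$-subalgebra of $(1-e)B^{**}\oplus(eB^{**})^{\op}$, with the same Jordan product as $B$. Reorienting $B^\bullet$ with respect to the same pair of ideals returns $B$. If $B$ is prime, then $I_-=0$ or $I_+=0$, and accordingly $B^\bullet=B$ or $B^\bullet=B^{\op}$.
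\end{remark}

Given a map $f\colon A^1\to B$, we call a representation $\sigma$ of $B$ \emph{$\eps$-direct} if
\[\|\sigma(f(xy)-f(x)f(y))\|\le\eps\qquad\text{for all }x,y\in A^1,\]
and \emph{$\eps$-reversed} if this holds with $f(y)f(x)$ in place of $f(x)f(y)$. We will use Herstein's theorem \cite{He} that a Jordan homomorphism onto a prime ring of characteristic other than $2$ and $3$ is a homomorphism or an anti-homomorphism.

\begin{lemma}\label{dichotomy}
For every $\eps>0$ there is $\delta>0$ such that for any Jordan $\delta$-isomorphism $f\colon A^1\to B$, each irreducible representation of $B$ is $\eps$-direct or $\eps$-reversed.
\end{lemma}

\begin{proof}
Otherwise there are Jordan $\frac1n$-isomorphisms $f_n\colon A_n^1\to B_n$ and irreducible representations $\sigma_n$ of $B_n$ that are neither $\eps$-direct nor $\eps$-reversed. By \eqref{lip}, the formula $[x_n]\mapsto[\sigma_n(f_n(x_n))]$ is well defined on the unit ball of $\prod_\omega A_n$. By Definition~\ref{E}, it extends to a surjective linear Jordan homomorphism
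\[\textstyle J\colon\prod_\omega A_n\longrightarrow Q\coloneqq\prod_\omega\sigma_n(B_n).\]
For $x,y\in\sigma_n(B_n)$, Lemma~\ref{trans}(i) shows that $\|x\|\|y\|$ is the supremum of $\|xcy\|$ over the contractions $c\in\sigma_n(B_n)$. This identity passes to $Q$, so $Q$ is a prime ring. By Herstein's theorem, $J$ is multiplicative or anti-multiplicative. Pairs witnessing that the $\sigma_n$ are not $\eps$-direct rule out the first case. Pairs witnessing that they are not $\eps$-reversed rule out the second.
\end{proof}

The remaining point is that the two kinds of representations are separated by ideals of $B$ itself.

\begin{proposition}\label{orient}
For every $\eps>0$ there is $\delta>0$ such that any Jordan $\delta$-isomorphism $f\colon A^1\to B$ is an $\eps$-isomorphism $A^1\to B^\bullet$ for some reorientation of $B$.
\end{proposition}

\begin{proof}
We may assume $\eps<\frac18$. Take $\delta\le\eps$ as in Lemma~\ref{dichotomy}. Let $\Sigma_+$ and $\Sigma_-$ be the classes of $\eps$-direct and $\eps$-reversed irreducible representations of $B$. Together they contain all irreducible representations, and each character belongs to both. Define
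\[I_+=\bigcap_{\tau\in\Sigma_-}\ker\tau,\qquad I_-=\bigcap_{\tau\in\Sigma_+}\ker\tau,\]
where an empty intersection is $B$. Then $I_+\cap I_-=0$. We claim that for either sign,
\begin{equation}\label{claim}
\sigma\in\Sigma_\pm\text{ and }\dim\sigma\ge2\quad\Longrightarrow\quad\sigma(I_\pm)\ne0.
\end{equation}

Choose orthonormal vectors $\eta_1,\eta_2$ in the space of $\sigma$. By Lemma~\ref{trans}(i), there are contractions $c=c^*$ and $w$ in $B$ with
\[\sigma(c)\eta_1=\eta_1,\qquad\sigma(c)\eta_2=-\eta_2,\qquad\sigma(w)\eta_1=\eta_2.\]
Put $b=c_-wc_+$ and $b'=c_+$. Then $\|\sigma(bb')\|=1$, whereas $b'b=0$ in $B$. Choose $a,a'\in A^1$ with $f(a)$ and $f(a')$ within $\delta$ of $b$ and $b'$, respectively. Then
\[\|\sigma(f(a)f(a'))\|\ge1-3\delta,\qquad\|f(a')f(a)\|\le3\delta.\]
If $\sigma\in\Sigma_+$, the element $z=f(aa')$ satisfies $\|\sigma(z)\|\ge1-4\eps>\frac12$, while $\|\tau(z)\|\le4\eps<\frac12$ for all $\tau\in\Sigma_-$. So $(|z|-\frac12)_+$ lies in $I_+$ but not in $\ker\sigma$. If $\sigma\in\Sigma_-$, the same argument applies with $z=f(a'a)$. This proves \eqref{claim}.

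It follows that every irreducible representation of $B/(I_++I_-)$ is a character, so this quotient is commutative. Let $B^\bullet$ be the associated reorientation, with central projection $e$, and let $\sigma$ be any irreducible representation of $B$. If $\sigma(e)=1$, then $\sigma(I_-)\neq0$, so $\sigma\notin\Sigma_+$. In this case $\sigma\in\Sigma_-$ and $\sigma(x\bullet y)=\sigma(yx)$. If $\sigma(e)=0$, then by \eqref{claim} either $\sigma\notin\Sigma_-$ or $\sigma$ is a character. In this case $\sigma\in\Sigma_+$ and $\sigma(x\bullet y)=\sigma(xy)$. Either way,
\[\|\sigma(f(aa')-f(a)\bullet f(a'))\|\le\eps\qquad(a,a'\in A^1).\]
Taking the supremum over $\sigma$ gives Definition~\ref{E}(e). The other four conditions do not involve the product.
\end{proof}

\section{An approximate Jordan isomorphism from an approximate isometry}\label{s:metric}

In this section $X(A)$ denotes the unit ball of $A$, its unit sphere, or its unitary group. In the last two cases all algebras are assumed unital.

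Approximate isometries become exact in an ultraproduct. To return to the original algebras, we need a formula expressing the resulting Jordan isomorphism in terms of the isometry. The following lemma supplies one, and it applies to non-unital algebras and to isometries that are only real-linear.

\begin{lemma}\label{formula}
Let $g\colon X(A)\to X(B)$ be a surjective isometry. Then there is a Jordan $^*$-isomorphism $J\colon A\to B$ such that for every positive $a\in A$ of norm one,
\begin{equation}\label{J}
J(a)=\begin{cases}|g(a)|&\text{for balls and spheres,}\\ \arccos\re\big(g(1)^*g(e^{ia})\big)&\text{for unitary groups.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
For unitary groups, take $J$ from Theorem~\ref{isom}(iv). Then $\re(g(1)^*g(e^{ia}))=\cos J(a)$ and $0\le J(a)\le1$, which gives \eqref{J}.

In the other two cases, Theorem~\ref{isom}(i) and (ii) extend $g$ to a surjective real-linear isometry $A\to B$. Its second adjoint is a surjective real-linear isometry $G\colon A^{**}\to B^{**}$, which preserves triple products by Theorem~\ref{isom}(iii). Put $u=G(1)$. Then $\{u,u,y\}=y$ for all $y\in B^{**}$. Taking $y=1$ gives $uu^*+u^*u=2$, so the contraction $u$ is unitary.

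The real-linear bijection $J_0=u^*G(\cdot)$ is unital and preserves triple products. It therefore preserves $x\circ y=\{x,1,y\}$ and $x^*=\{1,x,1\}$. Let $J\colon A^{**}\to B^{**}$ be the complex-linear extension of the restriction of $J_0$ to the self-adjoint part. This is a Jordan $^*$-isomorphism. For positive $a\in A$ we have $G(a)=uJ(a)$, so $J(a)=|G(a)|\in B$. This proves \eqref{J} and shows that $J(A)\subset B$.

For the reverse inclusion, let $(e_\lambda)$ be an increasing approximate unit of $A$. As $J$ is an order isomorphism, the net $(J(e_\lambda))$ in $B$ increases to $1$ in $B^{**}$. By Dini's theorem it is an approximate unit of $B$. For $b\in B$ we get
\[ub=\lim_\lambda uJ(e_\lambda)b=\lim_\lambda G(e_\lambda)b\in B=G(A).\]
So $b=J_0(a)$ for some $a\in A$. If $b$ is self-adjoint, then so is $a$, and $b=J(a)$. Hence $J(A)=B$.
\end{proof}

\begin{proposition}\label{jordan}
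For every $\eps>0$ there is $\delta>0$ such that if $\dGH(X(A),X(B))<\delta$, then there is a Jordan $\eps$-isomorphism $A^1\to B$.
\end{proposition}

\begin{proof}
Suppose that $\dGH(X(A_n),X(B_n))<\frac1n$ and that no pair $(A_n,B_n)$ admits a Jordan $\eps$-isomorphism. Choose maps $g_n\colon X(A_n)\to X(B_n)$ that change distances by at most $\frac2n$ and have $\frac2n$-dense range. Set $\bA=\prod_\omega A_n$ and $\bB=\prod_\omega B_n$. Then $g([x_n])=[g_n(x_n)]$ defines a surjective isometry $X(\bA)\to X(\bB)$. Let $J\colon\bA\to\bB$ be given by Lemma~\ref{formula}.

For positive $a\in A_n$ of norm one, define $j_n(a)\in B_n$ by the right side of \eqref{J}, with $g_n$ in place of $g$. Extend $j_n$ to the positive cone by $j_n(ta)=tj_n(a)$ for $t\ge0$. Then $\|j_n(a)\|\le4\|a\|$. Continuous functional calculus commutes with ultraproducts, so $J([a_n])=[j_n(a_n)]$ for every bounded sequence of positive elements. Now put
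\[f_n(x)=\sum_{k=0}^3i^k\,j_n\big((\re(i^{-k}x))_+\big)\qquad(x\in A_n^1).\]
Since $x=\sum_{k=0}^3i^k(\re(i^{-k}x))_+$ and $J$ is linear, we have
\begin{equation}\label{internal}
J([x_n])=[f_n(x_n)]
\end{equation}
for every sequence of contractions $x_n\in A_n$.

Each $f_n$ violates one of the five conditions defining a Jordan $\eps$-isomorphism. So one fixed condition fails for all $n$ in some member of $\omega$. Choosing witnesses and using \eqref{internal}, we find that $J|_{\bA^1}$ violates the exact version of that condition. This is impossible, because $J$ is a Jordan $^*$-isomorphism and hence also a surjective isometry.
\end{proof}

\section{Amir--Cambern theorems for nuclear $\Cs$-algebras}\label{s:final}

We can now combine the three preceding sections.

\begin{proof}[Proof of Theorem~\ref{D}]
Given $\eps>0$, choose $0<\eps_1\le\eps_0$ with $(C_0+1)\eps_1<\eps$. Proposition~\ref{orient}, applied to $\eps_1$, gives a tolerance $\eps_2$. Proposition~\ref{jordan}, applied to $\eps_2$ for each of the three choices of $X$, gives $\delta$. If $\dGH(X(A),X(B))<\delta$, then there is a Jordan $\eps_2$-isomorphism $A^1\to B$, and it is an $\eps_1$-isomorphism into some reorientation $B^\bullet$. By Theorem~\ref{F}, $\dKK(A,B^\bullet)<\eps$.
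\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\delta_0$ be given by Theorem~\ref{D} for $\eps=\gamma_0$. By Theorem~\ref{cssww}, $A$ is $^*$-isomorphic to a reorientation $B^\bullet$. Hence $A$ is Jordan $^*$-isomorphic to $B$. Since $B$ is in turn a reorientation of $B^\bullet\cong A$, the assertion about prime algebras follows from Remark~\ref{reorient}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
Jordan $^*$-isomorphisms are isometric, so (i) implies (ii). Rescaling $T$ so that $\|T\|=\|T^{-1}\|$ shows that (ii) implies (iii) with $L=0$. By Theorem~\ref{A}, it remains to show that (iii) gives $\dGH(A^1,B^1)\le M^2-1$.

We may assume $T(0)=0$. For $r>0$, the map $T_r(x)=T(rx)/r$ satisfies (iii) with $t=L/r$ in place of $L$. Set
\[\gamma=M\big(M(1+2t)-1\big)+2t,\qquad R=\{(x,y)\in A^1\times B^1:\|T_r(x)-y\|\le\gamma\}.\]
For $x\in A^1$ we have $\|T_r(x)\|\le M+t\le1+\gamma$, so $R$ projects onto $A^1$. Given $y\in B^1$, choose $x\in A$ with $\|T_r(x)-y\|\le t$. Then $\|x\|\le M(1+2t)$, and $x'=x/\max(1,\|x\|)$ satisfies $(x',y)\in R$. Thus $R$ is a correspondence. Its distortion is at most $2(M-1)+t+2\gamma$, which tends to $2(M^2-1)$ as $r\to\infty$.
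\end{proof}

\begin{example}
The irrational rotation algebras $A_\vartheta$ with $0<\vartheta<\frac12$ are simple, separable, and nuclear. They are pairwise non-isomorphic, and each is isomorphic to its opposite. By \cite{Ki}, they are all isomorphic as Banach spaces. By Theorem~\ref{A}, any two of their unit balls, and any two of their unitary groups, are nevertheless at Gromov--Hausdorff distance at least $\delta_0$.
\end{example}

Separability cannot be dropped from Theorem~\ref{cssww}, by an example of Choi and Christensen \cite{CC}. Theorem~\ref{D} has no such restriction, however, and it also gives a nonlinear version of the injective case of Roydor's theorem \cite{Ro}.

\begin{corollary}
Let $N$ be an injective von Neumann algebra. There is $\delta>0$ such that every $\Cs$-algebra $B$ with $\dGH(N^1,B^1)<\delta$ is Jordan $^*$-isomorphic to $N$.
\end{corollary}

\begin{proof}
The bounded Hochschild cohomology groups $H^2(N,N)$ and $H^3(N,N)$ vanish (see \cite{SS}). By the theorem of Johnson \cite{Jo} and Raeburn--Taylor \cite{RT}, there is therefore $\kappa>0$ such that every associative product on $N$ within $\kappa$ of the given one defines an isomorphic algebra. Choose $0<\eps<\frac12$ with $6\eps/(1-2\eps)^2<\kappa$, and take $\delta$ from Theorem~\ref{D}.

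We may then regard $N$ and some $B^\bullet$ as $\Cs$-subalgebras of $\BB(H)$ whose unit balls are at Hausdorff distance less than $\eps$. Injectivity provides a contractive projection of $\BB(H)$ onto $N$. Its restriction $T\colon B^\bullet\to N$ satisfies $\|T(b)-b\|\le2\eps\|b\|$. So $T$ is bounded below by $1-2\eps$. It is surjective by Riesz's lemma, since each element of $N^1$ is within $\eps$ of its range. Furthermore,
\[\|T(b\bullet b')-T(b)T(b')\|\le6\eps\|b\|\|b'\|.\]
Hence the product $(x,y)\mapsto T(T^{-1}(x)\bullet T^{-1}(y))$ on $N$ is within $\kappa$ of the given one. So $B^\bullet$ and $N$ are isomorphic as algebras, and by Gardner's theorem \cite{Ga} they are $^*$-isomorphic.
\end{proof}

\end{document}
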